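\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak m}
\newcommand{\lasu}{\mathfrak L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\hgt}{\operatorname{ht}}

\title[Halperin's conjecture]{Derivations of complete intersections and Halperin's conjecture on elliptic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

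\begin{document}

\begin{abstract}
We prove Halperin's conjecture: the rational Serre spectral sequence of a fibration whose fibre is elliptic with positive Euler characteristic collapses at $E_2$. The base and the monodromy are arbitrary and, if ellipticity is read on the complete Lie model, the fibre need not be simply connected. The result follows from a theorem in commutative algebra. A positively graded artinian complete intersection $A$, over a field of characteristic $0$ or $p>\dim A$, has no non-zero derivation of negative degree and no non-zero nilpotent derivation of degree zero. The bound on $p$ is sharp.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{BFMT}, Buijs, F\'elix, Murillo and Tanr\'e lay the foundations of a rational homotopy theory for arbitrary spaces, based on a functor $X\mapsto\lasu_X$ with values in complete differential graded Lie algebras. If $X$ is a connected finite complex and $a$ is a vertex, they show that the component $\lasu_X^a$ realizes the Bousfield--Kan $\Q$-completion of $X$, and that $H(\lasu^a_X)$ is the homotopy Lie algebra of the Sullivan minimal model of $X$. The classical dichotomy, which is among their motivations, sorts finite complexes according to whether this Lie algebra is finite dimensional. This paper concerns the finite dimensional side.

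We say that a connected finite complex $X$ is \emph{positively elliptic} if
$$
\dim H(\lasu_X^a)<\infty\quad\text{and}\quad \chi(X)>0 .
$$
When $X$ is simply connected, the first condition means $\dim\pi_*(X)\otimes\Q<\infty$, and these are the $F_0$-spaces. They include the even dimensional spheres and the simply connected homogeneous spaces and biquotients of compact Lie groups of equal rank. In 1976, S.~Halperin conjectured that the rational Serre spectral sequence of a fibration of simply connected spaces collapses whenever the fibre is an $F_0$-space; see the list of problems in \cite[\S39]{FHT}. Our first result proves the conjecture, with no hypothesis on fundamental groups.

\begin{theorem}\label{thm:collapse}
Let $X\to E\to B$ be a fibration with $B$ path connected and $X$ positively elliptic. Then its rational Serre spectral sequence collapses at $E_2$. In particular, if $\pi_1(B)$ acts trivially on $H^*(X;\Q)$, the restriction $H^*(E;\Q)\to H^*(X;\Q)$ is surjective and
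$$
H^*(E;\Q)\cong H^*(B;\Q)\otimes H^*(X;\Q)
$$
as $H^*(B;\Q)$-modules.
\end{theorem}

The cohomology of a positively elliptic complex is an artinian complete intersection, and Meier \cite{Me} showed that the conjecture is equivalent to the absence of derivations of negative degree on these algebras. We prove more.

\begin{theorem}\label{thm:der}
Let $A=\kk[x_1,\dots,x_n]/(f_1,\dots,f_n)$ be finite dimensional, where the $x_i$ have positive degrees and the $f_j$ are homogeneous of positive degree. Suppose that the characteristic of the field $\kk$ is $0$ or $p>\dim_\kk A$. Then:
\begin{enumerate}
\item Every derivation of $A$ of negative degree is zero.
\item Every nilpotent derivation of $A$ of degree $0$ is zero.
\item In characteristic $0$, the identity component of the group of graded automorphisms of $A$ is a torus.
\end{enumerate}
\end{theorem}

Assertion (3) is what allows arbitrary monodromy in Theorem~\ref{thm:collapse}. Assertion (1) also settles a conjecture of S.~S.-T.~Yau on moduli algebras of weighted homogeneous singularities (Corollary~\ref{cor:yau}). For self-equivalences we obtain the following.

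\begin{theorem}\label{thm:aut}
Let $X$ be a simply connected positively elliptic complex. Then $B\aut_1(X)$ has the rational homotopy type of a finite product of Eilenberg--Mac Lane spaces of even degrees, and the group of homotopy classes of self-equivalences of $X$ is virtually abelian.
\end{theorem}

\medskip
Halperin's conjecture was known in a number of cases. Thomas \cite{Th} and Lupton \cite{Lu} proved it when the cohomology has at most two and three generators, respectively. It holds under the hard Lefschetz property \cite{Bl,Me} and for homogeneous spaces (Shiga and Tezuka \cite{ST}), and the class of spaces satisfying it is closed under fibrations (Markl \cite{Ma}). Papadima and Paunescu \cite{PP} proved it under a reducedness hypothesis on the relations, Chen, Yau and Zuo \cite{CYZ} when the relations have large degrees, and Kennard and Wu \cite{KW} in formal dimension at most $20$. In the direction of (3), Perepechko \cite{Pe} showed that the identity component of the automorphism group of a local artinian complete intersection is solvable. As far as we know, the general case has remained open.

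\medskip
The idea of the proof is as follows. Order the relations by degree. A derivation $\delta$ of negative degree lifts to a vector field with $\delta f_j\in(f_1,\dots,f_{j-1})$. One would like to take its leading term along a component of $f_1=0$, then along a component of $f_1=f_2=0$, and so on. Each leading term should be tangent to the component on which it lives, and at the origin this leaves no room for a non-zero vector. The difficulty is that these schemes are neither reduced nor normal. We get around it by passing to characteristic $p$ and raising the coefficients of $\delta$ to a large power $q=p^e$. The singularities then cause errors which are bounded independently of $q$, while the degree of $\delta$ provides a margin of size $q$.

The use of $q$-th powers to absorb bounded errors is the basic idea of the tight closure theory of Hochster and Huneke \cite{HH}; degree estimates in that theory go back to Smith \cite{Sm}. Our tangency statement is an algebraic form of Thom's condition $a_f$ in codimension one \cite{Hi}. The treatment of the monodromy follows the pattern of Deligne's degeneration criteria \cite{De}. The results of \cite{BFMT} are used only in Proposition~\ref{prop:F0}.

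\tableofcontents

\section{Graded complete intersections}\label{sec:ci}

Let $\kk$ be a field and $R=\kk[x_1,\dots,x_n]$, where $x_i$ has degree $w_i\ge1$. We write $\m=(x_1,\dots,x_n)$. All derivations are $\kk$-linear.

\begin{definition}
An \emph{artinian complete intersection} is a finite dimensional algebra $A=R/I$, where $I=(f_1,\dots,f_n)$ and $f_j$ is homogeneous of degree $d_j\geq 1$. The presentation is \emph{minimal} if $f_j\in\m^2$ for all $j$ and $d_1\le\dots\le d_n$.
\end{definition}

A relation with a non-zero linear part can be used to eliminate a variable, so minimal presentations exist. In Sections \ref{sec:ci} to \ref{sec:der} we fix one, and we set $N=\dim_\kk A$. We also set
$$
R_0=\kk,\qquad R_j=\kk[\,x_i\mid w_i<d_j\,]\quad(1\le j\le n),\qquad R_{n+1}=R.
$$
This is an increasing sequence of subalgebras, and $f_j\in R_j$ by minimality. Since $A$ is finite dimensional, every variable occurs in some $f_j$. Hence $R_n=R$.

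We collect the standard facts that we need.

\begin{lemma}\label{lem:standard}
Let $t_1,\dots,t_n$ be positive integers.
\begin{enumerate}
\item The sequence $f_1^{t_1},\dots,f_n^{t_n}$ is regular in any order.
\item Let $J=(f_1^{t_1},\dots,f_j^{t_j})$, let $P$ be a prime ideal containing $J$, and let
$$W=\{y\in R/J\mid Py=0\}.$$
If $\hgt P>j$, then $W=0$. If $\hgt P=j$, then $W$ is a torsion free $R/P$-module.
\item $R$ is generated by $N$ elements as a $\kk[f_1,\dots,f_n]$-module.
\item Suppose that $\kk$ has characteristic $p$ and that $q$ is a power of $p$. If $u\notin I$, then $u^q\notin(f_1^q,\dots,f_n^q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $f_j^{t_j}$ form a homogeneous system of parameters of the Cohen--Macaulay ring $R$. This gives (1), and shows that all associated primes of $R/J$ have height $j$; see \cite[\S2.1]{BH}. An associated prime of $W$ therefore has height $j$ and contains $P$, which gives (2). Assertion (3) is the graded Nakayama lemma. Finally, the Frobenius endomorphism of $R$ is flat \cite{Ku}. Hence $((f_1^q,\dots,f_n^q):u^q)$ is generated by the $q$-th powers of the elements of the proper ideal $(I:u)$. This gives (4).
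\end{proof}

\section{Twisted derivations along a divisor}

In this section $\kk$ has characteristic $p>N$, and $q$ denotes a power of $p$.

\begin{definition}
Let $W$ be an $R$-module. A \emph{$q$-derivation} is an additive map $\psi\colon R\to W$ which vanishes on $\kk$ and satisfies
$$\psi(rs)=r^q\psi(s)+s^q\psi(r).$$
\end{definition}

Thus $\psi$ is an ordinary derivation for the action of $R$ on $W$ through $q$-th powers, and $\psi(r)=\sum_i(\partial r/\partial x_i)^q\,\psi(x_i)$. If $\delta$ is a derivation of $R$ and $c\in R$, then $r\mapsto c\,(\delta r)^q$ is a $q$-derivation.

\begin{proposition}\label{prop:tangent}
Let $0\le j<n$ and $f=f_{j+1}$. Let $P\subset Q$ be primes of heights $j$ and $j+1$, with $f_1,\dots,f_j\in P$ and $f\in Q$. There is an integer $q_0$ with the following property. If $q\ge q_0$, if $W$ is a torsion free $R/P$-module, and if $\psi\colon R\to W$ is a $q$-derivation with $\psi(P)=0$ and $\psi(f)=0$, then
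$$\psi(Q)\subset f\,W_Q .$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:standard}(3), the domain $R/P$, which has dimension $n-j$, is generated by $N$ elements as a module over $\kk[f_{j+1},\dots,f_n]$. Hence $f_{j+1},\dots,f_n$ are algebraically independent in $R/P$. Likewise $f_{j+2},\dots,f_n$ are algebraically independent in $R/Q$. Let $K$ be the fraction field of $R/P$ and set
$$S=(R/P)_Q,\qquad L=\kk(f_{j+2},\dots,f_n)\subset S .$$
Then $[K:L(f)]\le N<p$, so $K$ is separable over $L(f)$. The derivations $\partial_l=\partial/\partial f_l$, $j+1\le l\le n$, therefore extend uniquely from $L(f)$ to $K$, and for every $g\in K$,
\begin{equation}\label{eq:dg}
dg=\partial_{j+1}(g)\,df+\sum_{l\ge j+2}\partial_l(g)\,df_l\qquad\text{in }\Omega_{K/\kk}.
\end{equation}

The ring $S$ is a one-dimensional local domain, essentially of finite type over $\kk$. Its normalization $\widetilde S$ is thus a semilocal Dedekind domain, finite over $S$. Let $\mathfrak r$ be the Jacobson radical of $\widetilde S$. We claim that
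\begin{equation}\label{eq:radical}
\partial_l(g)\in\mathfrak r\qquad\text{for } g\in Q\text{ and } l\ge j+2 .
\end{equation}

Let $O$ be the localization of $\widetilde S$ at a maximal ideal. It is a discrete valuation ring dominating $L[f]_{(f)}$. Its ramification index $e$ and the degree over $L$ of its residue field $E_0$ are at most $[K:L(f)]$, hence smaller than $p$. So $E_0$ is separable over $L$, and by Hensel's lemma the completion of $O$ is $E_0[[\pi]]$, with $L\subset E_0$. Write $f=v\pi^e$, where $v$ is a unit, and let $E$ be obtained from $E_0$ by adjoining an $e$-th root of $v(0)$. Then $E$ is separable over $L$, and $v$ has an $e$-th root in $E[[\pi]]$. With $\tau=v^{1/e}\pi$ we get
$$K\subset E((\tau)),\qquad f=\tau^e .$$
For $l\ge j+2$, extend $\partial_l$ from $L$ to $E$, and let it act on $E((\tau))$ coefficient by coefficient. The resulting derivation kills $f$, so it agrees with $\partial_l$ on $L(f)$, and hence on $K$ by separability. It maps $\tau E[[\tau]]$ into itself. Since $g\in Q$ has positive valuation, so does $\partial_l(g)$. This proves (\ref{eq:radical}).

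The $S$-module $\widetilde S/fS$ has finite length, so $f^a\widetilde S\subset fS$ for some $a$. Moreover $\mathfrak r^b\subset f\widetilde S$ for some $b$. With $q_0=ab$ we have $\mathfrak r^q\subset fS$ for all $q\ge q_0$.

Now let $\psi$ be as in the statement. Since $W$ is torsion free, $W\subset W_Q\subset W\otimes_{R/P}K$. Let $K$ act on the last space through $q$-th powers. Then $\psi$ induces a derivation from $R/P$ to this $K$-module, and so a $K$-linear map defined on $\Omega_{K/\kk}$. Apply it to (\ref{eq:dg}) with $g\in Q$. As $\psi(f)=0$, we get
$$\psi(g)=\sum_{l\ge j+2}\partial_l(g)^q\,\psi(f_l).$$
By (\ref{eq:radical}), each coefficient $\partial_l(g)^q$ lies in $fS$. Hence $\psi(g)\in fW_Q$.
\end{proof}

\section{Triangular derivations}

\begin{definition}
A derivation $\delta$ of $R$ is \emph{triangular} if it is homogeneous of degree $\le0$ and
$$\delta f_j\in(f_1,\dots,f_{j-1}),\qquad j=1,\dots,n .$$
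In particular $\delta f_1=0$.
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:triangular}
Suppose that $\kk$ has characteristic $0$ or $p>N$. If $\delta$ is a triangular derivation, then $\delta(R)\subset I$.
\end{theorem}

We first prepare a finite supply of primes and multipliers. It is essential that they are chosen before $q$.

\begin{lemma}\label{lem:family}
There are finite sets $\cF_0=\{((0),1)\},\cF_1,\dots,\cF_n$ of pairs $(P,c)$ with the following properties.
\begin{enumerate}
\item If $(P,c)\in\cF_j$, then $c$ is a non-zero homogeneous element of $R$, and $P$ is a prime ideal of $R$ which contains $f_1,\dots,f_j$ and is generated by homogeneous elements of $R_j$.
\item Let $(P,c)\in\cF_j$ with $j<n$, and let $z$ be a non-zero element of an $R$-module, killed by $P$ and by $f_{j+1}$. Then there is a pair $(Q,bc)\in\cF_{j+1}$, with $b\in R$, such that $P\subset Q$, $bz\neq0$ and $Qbz=0$.
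\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\cF_j$ has been constructed, and let $(P,c)\in\cF_j$. The ideal $\mathfrak a_0=P+(f_{j+1})$ is generated by homogeneous elements of $R_{j+1}$. Choose a filtration of the graded $R_{j+1}$-module $R_{j+1}/(\mathfrak a_0\cap R_{j+1})$ whose quotients are shifted copies of quotients of $R_{j+1}$ by homogeneous primes. Extend it to $R$, which is a polynomial ring over $R_{j+1}$. We obtain ideals
$$\mathfrak a_0\subset\mathfrak a_1\subset\dots\subset\mathfrak a_r=R,\qquad \mathfrak a_l=\mathfrak a_{l-1}+(b_l),$$
where $b_l$ is homogeneous and $Q_l=(\mathfrak a_{l-1}:b_l)$ is a prime generated by homogeneous elements of $R_{j+1}$. Clearly $Q_l\supset\mathfrak a_0$. Let $\cF_{j+1}$ be the set of all the pairs $(Q_l,b_lc)$ obtained in this way from the elements of $\cF_j$.

If $z$ is as in (2), let $l\geq 1$ be the least index with $\mathfrak a_lz\ne0$. Then $b_lz\neq0$ and $Q_lb_lz\subset\mathfrak a_{l-1}z=0$.
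\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangular} in characteristic $p>N$]
Set $u_i=\delta x_i$. Each $u_i$ is zero or homogeneous of degree at most $w_i$. Suppose, for a contradiction, that some $u_i$ is not in $I$.

For each pair $(P,c)$ of Lemma~\ref{lem:family}, fix a finite set of non-zero homogeneous generators of $P$. Choose a power $q$ of $p$ such that:
\begin{enumerate}
\item[(a)] $q>\deg(gc)$ for each of these pairs and each of the chosen generators $g$ of $P$;
\item[(b)] $q$ is at least the integer $q_0$ of Proposition~\ref{prop:tangent}, for all the primes $P\subset Q$ to which that proposition applies.
\end{enumerate}
This is possible because the primes in (b) are minimal primes of the ideals $(f_1,\dots,f_j)$, and so are finite in number.

\medskip
\noindent\emph{Step 1: choice of a chain of primes.}
We construct pairs $(P_j,c_j)\in\cF_j$, $0\le j\le n$, with $P_j\subset P_{j+1}$ and $c_j$ dividing $c_{j+1}$, and integers $1\le t_j\le q$, $1\le j\le n$. Writing
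$$J_j=(f_1^{t_1},\dots,f_j^{t_j}),\qquad I_j=J_j+(f_{j+1}^q,\dots,f_n^q),$$
we require that
\begin{equation}\label{eq:z}
z_j=(c_ju_1^q,\dots,c_ju_n^q)\in(R/I_j)^n\quad\text{is non-zero and killed by }P_j .
\end{equation}

For $j=0$ we take $P_0=(0)$ and $c_0=1$, and (\ref{eq:z}) is Lemma~\ref{lem:standard}(4). Suppose that the construction has been carried out up to $j<n$, and write $f=f_{j+1}$. Since $f^qz_j=0$, there is a largest integer $a$ with $f^az_j\ne0$, and $0\le a<q$. Set $t_{j+1}=q-a$; this defines $J_{j+1}$ and $I_{j+1}$. By Lemma~\ref{lem:standard}(1), multiplication by $f^a$ is an injective $R$-linear map
$$R/I_{j+1}\longrightarrow R/I_j .$$
Let $z$ be the class of $(c_ju_1^q,\dots,c_ju_n^q)$ in $(R/I_{j+1})^n$. Its image is $f^az_j$, which is non-zero and killed by $P_j$ and by $f$. The same is therefore true of $z$. Lemma~\ref{lem:family}(2) now provides $(P_{j+1},c_{j+1})=(Q,bc_j)$ such that $z_{j+1}=bz$ satisfies (\ref{eq:z}).

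\medskip
\noindent\emph{Step 2: the coordinates of low degree.}
We claim that, for $0\le j\le n$,
\begin{equation}\label{eq:low}
P_j\,c_j\,u_i^q\subset J_j\qquad\text{whenever }x_i\in R_{j+1}.
\end{equation}
For $j=n$ this is part of (\ref{eq:z}). Let $j<n$ and let $g$ be one of the chosen generators of $P_j$. By (\ref{eq:z}), the homogeneous element $gc_ju_i^q$ lies in $J_j+(f_{j+1}^q,\dots,f_n^q)$. Since $w_i\le d_{j+1}-1$, condition (a) shows that its degree is smaller than
$$q+q(d_{j+1}-1)=qd_{j+1}.$$
All of $f_{j+1}^q,\dots,f_n^q$ have degree at least $qd_{j+1}$. Hence $gc_ju_i^q\in J_j$, as claimed.

\medskip
\noindent\emph{Step 3: tangency.}
We prove by induction on $j$ that
\begin{equation}\label{eq:tan}
c_j\,(\delta g)^q\in J_j\qquad\text{for all }g\in P_j\cap R_j .
\end{equation}
This is trivial for $j=0$. Assume it for some $j<n$, and write
$$P=P_j,\quad Q=P_{j+1},\quad f=f_{j+1},\quad t=t_{j+1},\quad c_{j+1}=bc_j .$$
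Consider the derivation
$$\delta'=\sum_{x_i\in R_{j+1}}u_i\,\frac{\partial}{\partial x_i},$$
which agrees with $\delta$ on $R_{j+1}$, and the $q$-derivation
$$\varphi\colon R\longrightarrow R/J_j,\qquad \varphi(r)=c_j\,(\delta'r)^q .$$
It has the following three properties.
\begin{itemize}
\item By (\ref{eq:low}), it takes values in $W=\{y\in R/J_j\mid Py=0\}$.
\item It vanishes on $P$. Indeed, $P$ is generated by $P\cap R_j$. For $g\in P\cap R_j$ and $r\in R$ we have $\varphi(g)=0$ by (\ref{eq:tan}), and so $\varphi(gr)=g^q\varphi(r)=0$.
\item It vanishes on $f$. Indeed, $\delta'f=\delta f\in(f_1,\dots,f_j)$, and therefore $(\delta f)^q\in(f_1^q,\dots,f_j^q)\subset J_j$.
\end{itemize}

Fix $g\in Q\cap R_{j+1}$, and let $y$ be the class of $c_{j+1}(\delta g)^q$ in $R/J_{j+1}$. We must show that $y=0$. Note that $y$ is the image of $b\varphi(g)$. Moreover $(\delta g)^q$ is an $R$-linear combination of the $u_i^q$ with $x_i\in R_{j+1}\subset R_{j+2}$, so (\ref{eq:low}) for $j+1$ gives $Qy=0$.

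We apply Lemma~\ref{lem:standard}(2). If $\hgt P>j$, then $W=0$ and so $y=0$. If $\hgt Q>j+1$, then $y=0$ because $Qy=0$. There remains the case
$$\hgt P=j,\qquad \hgt Q=j+1,$$
in which $W$ is a torsion free $R/P$-module.

Let $x_i\in R_{j+1}$. Since $f\in Q$, relation (\ref{eq:low}) for $j+1$ gives $fc_{j+1}u_i^q\in J_j+(f^t)$, that is,
$$f\,b\varphi(x_i)\in f^t\,(R/J_j).$$
As $f$ is not a zero divisor on $R/J_j$, we can write $b\varphi(x_i)=f^{t-1}y_i$ with $y_i\in R/J_j$. For the same reason $Py_i=0$, so $y_i\in W$. On the other variables $\varphi$ vanishes. Hence $b\varphi(R)\subset f^{t-1}W$, and there is a unique map $\psi\colon R\to W$ with
$$b\varphi=f^{t-1}\psi .$$
It is a $q$-derivation which vanishes on $P$ and on $f$. By Proposition~\ref{prop:tangent} and condition (b), $\psi(g)\in fW_Q$. Thus $b\varphi(g)\in f^tW_Q$, and so $sy=0$ for some $s\notin Q$. But $y$ belongs to the submodule of $R/J_{j+1}$ killed by $Q$, which is torsion free over $R/Q$ by Lemma~\ref{lem:standard}(2). Hence $y=0$, and the induction is complete.

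\medskip
\noindent\emph{Step 4: conclusion.}
The prime $P_n$ contains $I$, so $P_n=\m$. Also $R_n=R$. Taking $j=n$ and $g=x_i$ in (\ref{eq:tan}), we find $c_nu_i^q\in J_n=I_n$ for every $i$. This says that $z_n=0$, which contradicts (\ref{eq:z}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangular} in characteristic $0$]
Suppose that $u_i=\delta x_i\notin I$ for some $i$. Choose expressions $\delta f_j=\sum_{l<j}a_{jl}f_l$, and expressions of a power of each variable as a combination of the $f_j$. Let $\Lambda\subset\kk$ be the finitely generated subring which is generated by $1/N!$ and by the coefficients of the $f_j$, of the $\delta x_l$ and of these expressions. Then $A_\Lambda=\Lambda[x_1,\dots,x_n]/(f_1,\dots,f_n)$ is a finitely generated $\Lambda$-module, and $A_\Lambda\otimes_\Lambda\kk=A$. After inverting one more non-zero element of $\Lambda$, we may assume that $A_\Lambda$ is free of rank $N$ and that one coordinate of $u_i$ in a basis is a unit.

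Reduce modulo a maximal ideal of $\Lambda$. The residue field is finite, of characteristic $p>N$. We obtain a minimal presentation of an artinian complete intersection of dimension $N$, together with a triangular derivation whose value on $x_i$ is not in the ideal of relations. This contradicts the case already proved.
\end{proof}

\section{Derivations and automorphisms}\label{sec:der}

\begin{proof}[Proof of Theorem~\ref{thm:der}]
We use a minimal presentation. A homogeneous derivation $\theta$ of $A$ lifts to a derivation $\delta$ of $R$ of the same degree, and $\delta(I)\subset I$.

(1) Suppose that the degree is negative. Then $\delta f_j$ is an element of $I$ of degree smaller than $d_j$, so it lies in the ideal generated by the $f_l$ with $d_l<d_j$. Thus $\delta$ is triangular, and $\theta=0$ by Theorem~\ref{thm:triangular}.

(2) Suppose that $\theta$ is nilpotent of degree $0$. Since $I\subset\m^2$, the derivation $\delta$ acts nilpotently on $\m/\m^2$. It therefore acts nilpotently on each $\m^s/\m^{s+1}$, and so on each homogeneous component of $R$. In particular it acts nilpotently on the graded vector space $I/\m I$. After a linear change among the $f_j$ of each degree, we may assume that
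$$\delta f_j\in\kk f_1+\dots+\kk f_{j-1}+\m I .$$
The elements of $\m I$ of degree $d_j$ lie in the ideal generated by the $f_l$ with $d_l<d_j$. Hence $\delta$ is triangular, and again $\theta=0$.

(3) We may assume that $\kk$ is algebraically closed. The graded automorphisms of $A$ form a linear algebraic group. The logarithm of a unipotent element of this group is a nilpotent derivation of degree $0$, which is zero by (2). So all the elements of the group are semisimple, and its identity component is a torus \cite[\S11]{Bo}.
\end{proof}

\begin{example}
The algebra $\kk[x]/(x^p)$ has dimension $p$ and, in characteristic $p$, it admits the derivation $\partial/\partial x$. So the bound on $p$ is sharp. The algebra $\kk[x,y]/(x^2,xy,y^2)$ has one more relation than it has variables, and it admits the derivation $x\,\partial/\partial y$, whose degree is negative if $\deg x<\deg y$.
\end{example}

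The next statement is Yau's conjecture. For its proof in at most four variables, see \cite{CXY,Ch}.

\begin{corollary}\label{cor:yau}
Let $g\in\mathbb C[x_1,\dots,x_n]$ be weighted homogeneous for positive weights, with an isolated singularity at the origin. Then the moduli algebra
$$\mathbb C[x_1,\dots,x_n]\big/\big(\partial g/\partial x_1,\dots,\partial g/\partial x_n\big)$$
has no non-zero derivation of negative weight.\hfill$\square$
\end{corollary}

\section{Fibrations with positively elliptic fibre}

We first check that the definition given in the Introduction leads to complete intersections for any fundamental group.

\begin{proposition}\label{prop:F0}
If $X$ is positively elliptic, then $H^*(X;\Q)$ is an artinian complete intersection concentrated in even degrees.
\end{proposition}

\begin{proof}
Let $(\Lambda V,d)$ be the minimal Sullivan model of $X$. By \cite[\S2]{BFMT}, $H(\lasu^a_X)$ is its homotopy Lie algebra, so $\dim V<\infty$.

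We claim that $V^1=0$. Otherwise $V=\Q x\oplus U$, where $x$ is a cocycle of degree $1$, and there is an exact sequence of complexes
$$0\to x\cdot\Lambda U\to\Lambda V\to\Lambda U\to0 .$$
Its connecting map is an endomorphism $\theta$ of $H(\Lambda U)$ of degree $0$. By the nilpotence condition on Sullivan algebras, $\theta$ is nilpotent on each of the finite dimensional spaces $H^i(\Lambda U)$. Hence $H^i(\Lambda U)\ne0$ implies $H^i(\Lambda V)\neq0$, and $H(\Lambda U)$ is finite dimensional. The exact sequence now gives $\chi(X)=0$, a contradiction.

Thus $V=V^{\ge2}$, both $V$ and $H(\Lambda V)$ are finite dimensional, and the Euler characteristic is positive. By Halperin's theorem (\cite{Ha}, \cite[\S32]{FHT}), such a minimal algebra is isomorphic to
\begin{equation}\label{eq:pure}
\bigl(\Lambda(x_1,\dots,x_n,y_1,\dots,y_n),d\bigr),\qquad dx_i=0,\quad dy_j=f_j,
\end{equation}
where the $x_i$ have even degrees and $f_1,\dots,f_n$ is a regular sequence in $\Q[x_1,\dots,x_n]$. Its cohomology is $\Q[x_1,\dots,x_n]/(f_1,\dots,f_n)$.
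\end{proof}

Together with the Leray--Hirsch theorem, Proposition~\ref{prop:F0} reduces Theorem~\ref{thm:collapse} to the first case of the following result.

\begin{theorem}\label{thm:ss}
Let $X\to E\to B$ be a fibration with $B$ path connected, and suppose that $H=H^*(X;\kk)$ is an artinian complete intersection concentrated in even degrees. The Serre spectral sequence with coefficients in $\kk$ collapses at $E_2$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\kk=\Q$;
\item[(ii)] $\kk=\F_p$ with $p>\dim H$, and $\pi_1(B)$ acts trivially on $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $r\ge2$, consider the linear map
$$
\partial\colon\Hom^{1-r}(H,H)\longrightarrow\Hom^{1-r}(H\otimes H,H),\qquad
(\partial h)(a\otimes b)=h(ab)-h(a)b-a\,h(b).
$$
Its kernel consists of derivations of negative degree, so $\partial$ is injective by Theorem~\ref{thm:der}(1). It is equivariant for the group $G$ of graded automorphisms of $H$, through which $\pi_1(B)$ acts. In case (i), the identity component of $G$ is a torus by Theorem~\ref{thm:der}(3), so the rational representations of $G$ are completely reducible. Hence $\partial$ has a $\pi_1(B)$-equivariant retraction. This is obvious in case (ii).

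Let $\cH^t$ be the local system on $B$ with fibre $H^t$. For each local system $\cM$ of finite rank on $B$, there is a Serre spectral sequence
$$E_2^{s,t}(\cM)=H^s(B;\cM\otimes\cH^t)\Longrightarrow H^{s+t}(E;\cM).$$
It is natural in $\cM$, and the cup products $E_r(\cM)\otimes E_r(\cM')\to E_r(\cM\otimes\cM')$ satisfy the Leibniz rule. We show by induction on $r\ge2$ that $d_r=0$ for all $\cM$. We may thus assume that $E_r=E_2$.

Let $\iota_t\in E_r^{0,t}((\cH^t)^\vee)=H^0(B;\Hom(\cH^t,\cH^t))$ be the identity, and set
$$\theta=\sum_t d_r\iota_t\in H^r\bigl(B;\Hom^{1-r}(\cH,\cH)\bigr).$$
The product $\iota_t\iota_{t'}$ is the image of $\iota_{t+t'}$ under the map of coefficients $(\cH^{t+t'})^\vee\to(\cH^t\otimes\cH^{t'})^\vee$ dual to multiplication. Apply $d_r$ to this equality. Naturality and the Leibniz rule give $\partial_*\theta=0$; no signs occur since $H$ is evenly graded. As $\partial$ has an equivariant retraction, $\theta=0$. So $d_r\iota_t=0$ for all $t$.

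Finally, let $\alpha\in E_r^{s,t}(\cM)=H^s(B;\cM\otimes\cH^t)$, and let $\alpha'$ be the same class viewed in $E_r^{s,0}(\cM\otimes\cH^t)$. Then $\alpha$ is the image of $\alpha'\iota_t$ under the evaluation $\cM\otimes\cH^t\otimes(\cH^t)^\vee\to\cM$. Both $\alpha'$ and $\iota_t$ are $d_r$-cycles, so $d_r\alpha=0$.
\end{proof}

\begin{example}
The bound in (ii) is sharp. In the fibration
$$\mathbb CP^{p-1}\to BU(p-1)\to BPU(p),$$
the cohomology of the fibre has dimension $p$. The mod $p$ spectral sequence does not collapse, because $H^3(BPU(p);\F_p)\ne0$ while $H^3(BU(p-1);\F_p)=0$.
\end{example}

Amann and Kapovitch \cite{AK} proved the next statement under the assumption that the cohomology of the fibre has no derivations of negative degree. By Theorem~\ref{thm:der}, that assumption always holds.

\begin{corollary}
Let $X\to E\to B$ be a fibration of simply connected spaces of finite type, with $X$ positively elliptic. Then $E$ is formal if and only if $B$ is formal.\hfill$\square$
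\end{corollary}

\section{Self-equivalences}

Let $X$ be a simply connected positively elliptic complex, with minimal model $(\Lambda V,d)$ as in (\ref{eq:pure}). We write $w_i=\deg x_i$, $d_j=\deg f_j$, $H=H^*(X;\Q)$ and $b_i=\dim H^i$. As usual, $\aut_1(X)$ is the monoid of self-maps of $X$ homotopic to the identity. The computation below is the one by which Meier \cite{Me} reformulated the conjecture.

\begin{proposition}\label{prop:baut}
The rational homotopy of $B\aut_1(X)$ is concentrated in even degrees, and for $m\ge2$ even,
$$\dim\pi_m\bigl(B\aut_1(X)\bigr)\otimes\Q=\sum_{j=1}^nb_{d_j-m}-\sum_{i=1}^nb_{w_i-m}.$$
\end{proposition}

\begin{proof}
For $s\ge1$, the space $\pi_{s+1}(B\aut_1(X))\otimes\Q$ is the homology in degree $s$ of the complex of derivations of $(\Lambda V,d)$, graded by the amount by which they lower degrees \cite[\S11]{Su}. The quasi-isomorphism $(\Lambda V,d)\to(H,0)$ allows us to use instead the derivations from $\Lambda V$ to $H$. That complex is the direct sum, over the even integers $m$, of the maps
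$$\bigl(\partial f_j/\partial x_i\bigr)\colon\bigoplus_iH^{w_i-m}\longrightarrow\bigoplus_jH^{d_j-m},$$
with source in degree $m$ and target in degree $m-1$. The kernel of this map is the space of derivations of $H$ of degree $-m$. For $m>0$ it is zero by Theorem~\ref{thm:der}(1), and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
By Proposition~\ref{prop:baut}, the minimal Sullivan model of the simply connected space $B\aut_1(X)$ has finitely many generators, all of even degree. Its differential is therefore zero. This proves the first assertion.

Let $\mathcal E(X)$ be the group of homotopy classes of self-equivalences of $X$. By the theorem of Sullivan and Wilkerson (\cite[\S10]{Su}, \cite{Wi}), it is finitely generated and the map $\mathcal E(X)\to\mathcal E(X_\Q)$ has finite kernel. A morphism $(\Lambda V,d)\to(H,0)$ kills the $y_j$ for degree reasons, so it is determined by its effect on cohomology. Hence $\mathcal E(X_\Q)$ embeds in the group of graded automorphisms of $H$, which is virtually abelian by Theorem~\ref{thm:der}(3). It follows that $\mathcal E(X)$ has a subgroup of finite index which is finitely generated and has finite commutator subgroup. The centre of such a group has finite index, so $\mathcal E(X)$ is virtually abelian.
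\end{proof}

\end{document}
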